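\documentclass[12pt, a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\newcommand{\D}{\Delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\title{Higher Order Lane--Emden Equations with Oscillating Isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider positive solutions of
$$(-\D)^mu=u^p\quad\text{in }B_1\setminus\{0\}\subset\R^n,\qquad \frac{n}{n-2m}<p<\frac{n+2m}{n-2m},$$
and ask whether $|x|^{\frac{2m}{p-1}}u(x)$ has a limit at the origin, as it does for $m=1$ by a theorem of Gidas and Spruck. We prove that it does, for every $m$, when $n\le 2m+8$. In general it does not: there are solutions with a non-constant log-periodic profile for every $m\geq100$, and for every value of $n-2m\geq9$ if $m$ is large. For supercritical $p$ we show that radial entire solutions are unique up to scaling and asymptotically homogeneous when $n\le 2m+8$, and that both properties can fail for every $m\geq12$.
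\end{abstract}

\section{Introduction to the problem}
The subject of this paper is the higher order Lane--Emden equation
\begin{equation}\label{eq-main}(-\D)^mu=u^p,\qquad u>0,\end{equation}
in dimension $n>2m$, where $m\geq1$ is an integer and $p>\frac{n}{n-2m}$. Set
$$\theta:=\frac{2m}{p-1}\in(0,n-2m),\qquad p_S:=\frac{n+2m}{n-2m}.$$
The equation is preserved by the scaling $u_\rho(x):=\rho^\theta u(\rho x)$, and it has the homogeneous solution
$$L|x|^{-\theta},\qquad L^{p-1}:=\prod_{j=0}^{m-1}(\theta+2j)(n-2m-\theta+2j).$$

For $m=1$ and $p<p_S$, Gidas and Spruck \cite{GS} proved that every solution with a non-removable singularity at the origin satisfies
\begin{equation}\label{limit}\lim_{x\to0}|x|^\theta u(x)=L.\end{equation}
This was extended by means of monotonicity formulas to $m=2$ in \cite{HLY,Yang} and to $m=3$ in \cite{AW}. For general $m$ the upper bound $u\le C|x|^{-\theta}$ is known \cite{HLY}, but to our knowledge the validity of \eqref{limit} has remained open. At $p=p_S$ the picture is different, since conformal invariance leads to a family of solutions for which $|x|^\theta u$ is periodic in $\log|x|$. See \cite{CGS,FK,JX}, and the recent classification for all $m$ by K\"onig \cite{Konig}. For $p>p_S$ and $m=1,2$, the radial entire solution is unique up to scaling and behaves like $L|x|^{-\theta}$ at infinity \cite{GG,JL}.

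Our positive results hold under the condition
\begin{equation}\label{R} m\le4,\qquad\text{or}\qquad\Big|\theta-\frac{n-2m}{2}\Big|\le4,\qquad\text{or}\qquad p\le1+\frac{2}{m^2}.\end{equation}
The second alternative is automatic if $n\le2m+8$. For subcritical exponents we have:

\begin{theorem}\label{thm-limit}
Let $\frac n{n-2m}<p<p_S$, and let $u\in C^{2m}(B_1\setminus\{0\})$ be a solution to \eqref{eq-main} whose singularity at $0$ is not removable. Then $C^{-1}\le|x|^\theta u(x)\le C$ near $0$. If \eqref{R} holds, then so does \eqref{limit}. In particular, \eqref{limit} holds in the whole range of $p$ if $n\le2m+8$, if $n\geq2m^3+2m$, or if $m\le4$.
\end{theorem}

The next theorem answers the general question in the negative. It also shows that the constant $4$ in the second alternative of \eqref{R}, and the constant $8$ above, are optimal.

\begin{theorem}\label{thm-periodic}
In each of the following cases $\frac n{n-2m}<p<p_S$, and \eqref{eq-main} has a solution in $\R^n\setminus\{0\}$ of the form $u(x)=|x|^{-\theta}\phi(\log|x|)$, with $\phi$ positive, periodic and non-constant.
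\begin{itemize}
\item[(i)] $m\geq100$, $n=4m+20$ and $p=2$.
\item[(ii)] $n=2m+N$ and $p=1+\frac{2m}{\theta}$, where the integer $N\geq9$ and $\theta\in(\frac N2+4,N)$ are arbitrary, and $m\geq m_0(N,\theta)$.
\end{itemize}
\end{theorem}

For supercritical exponents the same mechanism affects smooth entire solutions. We call $u$ stable if $(-\D)^m-pu^{p-1}\geq0$ on $C_c^\infty(\R^n)$.

\begin{theorem}\label{thm-entire} Let $p>p_S$.
\begin{itemize}
\item[(i)] If \eqref{R} holds, then a radial solution to \eqref{eq-main} in $\R^n$ is determined by $u(0)$, and $r^\theta u(r)\to L$ as $r\to\infty$.
\item[(ii)] If $m\geq12$, $p\geq p_0(m)$ and $n\geq n_0(m,p)$, then \eqref{eq-main} has two smooth stable radial solutions $u_1,u_2$ in $\R^n$ such that
$$r^\theta u_1(r)\to L,\qquad r^\theta u_2(r)-\phi(\log r)\to0\qquad\text{as }r\to\infty,$$
with $\phi$ positive, periodic and non-constant.
\end{itemize}
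\end{theorem}

In particular, no monotonicity formula which forces blow-up or blow-down limits to be homogeneous, such as that of \cite{DDWW}, can hold for all orders and all non-critical exponents.

A related phenomenon is known for the ordinary differential equation $y^{(m)}=y^p$. Kozlov \cite{Kozlov} found blow-up solutions with a log-periodic profile for large $m$, and Astashova \cite{Ast} found them for $m=12,13,14$; see also \cite{DLS} for boundary blow-up. The idea of looking for a Hopf bifurcation comes from these works. After a change of variables their equation is the limit of ours as $n\to\infty$ with $p$ fixed, which explains the number $12$.

One step in the proof of Theorem \ref{thm-entire}(ii) draws on the work of Hyder and Wei \cite{HW} on prescribed volume. Building on \cite{MR}, they view a radial poly-harmonic equation with increasing nonlinearity as a chain along which inequalities are passed from link to link, and they study the solution at the borderline value of a parameter. In Lemma \ref{periodic} we compare a solution with its reflections along a similar chain, the parameter being the center of reflection. This is where the constant $4$ appears. The solutions in Theorem \ref{thm-entire}(ii) come from the borderline of an ordered family. We need the comparison lemma in a form that counts sign changes, which is due to Mallet-Paret and Smith \cite{MS}. Sign counting is also central in \cite{Konig}.

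We do not determine all triples $(m,n,p)$ for which \eqref{limit} holds. For instance, the first order at which it fails is only shown to lie between $5$ and $100$.

\medskip

\noindent\textbf{Notations} We write $r=|x|$, $u(r)$ for a radial function $u(x)$, and $D=\frac{d}{dt}$. The Riesz potential inverting $(-\D)^m$ is denoted by $I$.

\section{Proof of the theorems}
Let $p\neq p_S$. Denote by $a>b>0$ the two numbers $\frac\theta2$ and $\frac{n-2m-\theta}{2}$, and set $d:=a-b=|\theta-\frac{n-2m}2|$. We write $u(r)=Lr^{-\theta}v(t)$, with $t=2\log r$ if $p<p_S$ and $t=-2\log r$ if $p>p_S$. Then \eqref{eq-main} becomes
\begin{equation}\label{ode}P(D)v=v^p,\end{equation}
where
$$P(\lambda):=\prod_{j=0}^{m-1}\Big(1+\frac{\lambda}{b+j}\Big)\Big(1-\frac{\lambda}{a+j}\Big)=\prod_{j=0}^{m-1}\Big(1+\frac{\lambda(d-\lambda)}{(a+j)(b+j)}\Big).$$
In the lemmas on \eqref{ode}, the numbers $p>1$ and $a>b>0$ are independent, and the second alternative in \eqref{R} is read as $d\le4$.

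We have $P(i\xi)=M(\xi)e^{i\Phi(\xi)}$, where $M$ increases strictly from $1$ to $\infty$ on $[0,\infty)$ and
$$\Phi(\xi):=\sum_{j=0}^{m-1}\Big(\arctan\frac{\xi}{b+j}-\arctan\frac{\xi}{a+j}\Big).$$
The function $\Phi$ is positive on $(0,\infty)$ and tends to $0$ at both ends. Moreover,
\begin{equation}\label{phase}\Phi'>0\ \text{ on }[0,\sqrt{ab}),\qquad\text{and}\qquad\Phi<2\pi\ \text{ if }m\le4\text{ or }d\le4.\end{equation}
The first claim holds term by term. For the second one with $m>4$, pair $b+j+4$ with $a+j$.

Let $c_1,\dots,c_{2m}$ be any ordering of the numbers $b+j$ and $-(a+j)$, so that $P(D)=\prod(1+D/c_i)$. On bounded functions the inverse of $1+D/c$ is the convolution with $|c|e^{-ct}\mathbf 1_{\{ct>0\}}$. The convolution $K$ of these $2m$ kernels is positive on $\R$, and
\begin{equation}\label{kernel}K*e^{\lambda t}=\frac{e^{\lambda t}}{P(\lambda)}\quad\text{for }-b<\lambda<a.\end{equation}
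A bounded solution $v\geq0$ to \eqref{ode} on $\R$ satisfies $v=K*v^p$. More generally,
\begin{equation}\label{chain}g_i:=(1+D/c_1)\cdots(1+D/c_i)v,\qquad g_0=v,\quad g_{2m}=v^p,\end{equation}
is the convolution of $v^p$ with the remaining kernels. Hence $v$ has bounded derivatives up to order $2m$, $v'\geq-bv$, and either $v>0$ or $v\equiv0$.

The difference of two positive solutions solves a linear equation
\begin{equation}\label{lin}P(D)w=\kappa(t)w\quad\text{on }\R,\qquad\kappa>0\text{ continuous}.\end{equation}
Put $w_0:=w$ and $w_i:=w_{i-1}'+c_iw_{i-1}$. When none of $w_0(t),\dots,w_{2m}(t)$ vanishes, let $N_w(t)$ be the number of sign changes in this list. Part (i) of the following comparison lemma is taken from \cite{MS}.

\begin{lemma}\label{comp} Let $w\not\equiv0$ solve \eqref{lin}, and let $W:=(w_0,\dots,w_{2m-1})$.
\begin{itemize}
\item[(i)] $N_w$ is defined outside a discrete set and is non-increasing. It decreases strictly across a multiple zero of any component of $W$.
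\item[(ii)] If $\kappa\to p$ and $W\to0$ as $t\to+\infty$, then $N_w>m$ on $\R$.
\item[(iii)] If $\kappa\to p$ and $W\to0$ as $t\to-\infty$, and \eqref{R} holds, then $N_w\le m$ on $\R$.
\end{itemize}
\end{lemma}

\begin{proof} Since $w_{2m}$ is a positive multiple of $(-1)^mw_0$, we may continue the list by $w_{i+2m}:=(-1)^mw_i$ and $c_{i+2m}:=c_i$. Then $w_{i-1}'+c_iw_{i-1}$ is always a positive multiple of $w_i$, and $N_w$ can be counted on any $2m+1$ consecutive terms. At a given $t_0$ we have $W(t_0)\neq0$, so we can take the first and last of these terms to be non-zero.

Let $w_i,\dots,w_{i+k-1}$ be a maximal block of terms vanishing at $t_0$. Integrating link by link, $w_{i+k-j}(t)$ is asymptotic to a positive multiple of $w_{i+k}(t_0)(t-t_0)^j$ for $1\le j\le k$. Thus $w_i,\dots,w_{i+k}$ lose $k$ sign changes at $t_0$, while the pair $w_{i-1},w_i$ gains at most one. A multiple zero means that $k\geq2$. This proves (i).

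For (ii) and (iii), let $N_\pm$ be the limit of $N_w$ at the end in question. Choose $t_k\to\pm\infty$ such that $|W(t)|\le|W(t_k)|$ for $\pm(t-t_k)\geq0$. A subsequence of $w(\cdot+t_k)/|W(t_k)|$ converges to a solution $z\not\equiv0$ of $P(D)z=pz$ which is bounded for $\pm t\geq0$ and has $N_z\equiv N_\pm$. Since $|P(\mu+i\xi)|$ increases strictly with $|\xi|$, two roots of $P=p$ with the same real part are equal or conjugate. Passing once more to a limit of normalized translates, we may therefore assume that
$$z=\re(Ce^{\lambda t}),\qquad P(\lambda)=p,\quad\lambda=\mu+i\xi,\quad\pm\mu\le0,\quad\xi\geq0.$$

\noindent\textbf{Case 1} $\xi=0$.

Here $\mu\neq0$, and $N_z$ is the number of indices with $\mu+c_i<0$. If $\mu>0$ this is at most $m$. If $\mu<0$, then $\mu<-b$ because $0\le P\le1$ on $[-b,0]$, and so $N_z>m$.

\medskip

\noindent\textbf{Case 2} $\xi>0$.

The functions $z_{i-1}$ and $z_i$ have opposite signs during a fraction $\arg(\lambda+c_i)/\pi$ of the time. Averaging in $t$ gives
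$$\pi(N_z-m)=\Theta:=\sum_{j=0}^{m-1}\big(\arg(b+j+\mu+i\xi)-\arg(a+j-\mu+i\xi)\big).$$
As $\Theta$ is an argument of $P(\lambda)=p$, it lies in $2\pi\mathbb Z$. If $\mu\le0$ then $\Theta\geq\Phi(\xi)>0$, which proves (ii).

Suppose that $\mu\geq0$ and $\Theta\geq2\pi$. Then $\Phi(\xi)\geq2\pi$, so $m>4$ and $d>4$ by \eqref{phase}. Also, $\Theta>0$ forces $\mu<d/2$, whence $P(\mu)\geq1$. The angles $\phi_j:=\arg(b+j+\lambda)\in(0,\frac\pi2)$ add up to more than $2\pi$, and so
$$\log p=\log|P(\lambda)|\geq-\sum\log\cos\phi_j\geq\frac12\sum\phi_j^2>\frac{2\pi^2}{m}.$$
Thus all three alternatives in \eqref{R} fail. This proves (iii).
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{periodic} Let $v$ be a non-constant positive periodic solution to \eqref{ode}, with least period $T=2\pi/\omega$. Then $v'$ has exactly two zeros per period, both simple, $|\log v|\le2m$, and
\begin{equation}\label{winding}|\Phi(\omega)-2\pi\ell|<\pi\quad\text{for some integer }\ell\geq1.\end{equation}
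Moreover $m>4$, $d>4$ and $p>1+2/m^2$.
\end{lemma}

\begin{proof} Let $\mathcal U$ be the set of smooth $T$-periodic functions with exactly two critical points per period, both non-degenerate.

\medskip

\noindent\textbf{Step 1} For every ordering, the functions $g_i$ in \eqref{chain} belong to $\mathcal U$.

If $w\not\equiv0$ is a periodic solution to \eqref{lin}, then $N_w$ is constant, so the zeros of each $w_i$ are simple. We apply this to $v'$ and to $v(\cdot+h)-v$ with $0<h<T$. It follows that the critical points of $v$ are non-degenerate, and that $t\mapsto(v,v')$ is a simple closed curve.

Suppose that $v$ has more than one local maximum per period. Let $A_1,B_1,A_2,B_2,\dots$ be its successive maximum and minimum values, starting from the global maximum. Then $B_1<A_2<A_1$. The arcs from $(A_1,0)$ to $(B_1,0)$ and from $(A_2,0)$ to $(B_2,0)$ are disjoint graphs in the lower half plane, so $B_1<B_2<A_2$. The same argument in the upper half plane gives $B_2<A_3<A_2$. By induction $(A_k)$ is strictly decreasing, contrary to periodicity. Hence $v\in\mathcal U$.

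By Rolle's theorem, the number of zeros of $g_i'$ in a period is non-decreasing in $i$. It equals $2$ for $i=0$ and $i=2m$, and therefore for all $i$.

\medskip

\noindent\textbf{Step 2} Definition of $\ell$.

For $g\in\mathcal U$ we compare $g$ with its reflection about $s$ by means of
$$R_g(s,y):=\frac{g(s+y)-g(s-y)}{\sin\omega y}.$$
This function is smooth on $\R^2$, and it is even and $T$-periodic in $y$. Its values at $y=0$ and $y=T/2$ are $2g'(s)/\omega$ and $-2g'(s+T/2)/\omega$.

Fix two consecutive minimum points of $g$. For $0\le y\le T/2$ there is between them exactly one superlevel interval of $g$ of length $2y$. Let $z_0^g(y)$ be its midpoint. The intervals are strictly nested, so $z_0^g$ is continuous and
\begin{equation}\label{osc}\max z_0^g-\min z_0^g<T/2.\end{equation}
Set $z_1^g(y):=z_0^g(T/2-y)+T/2$ and $z^g_{k+2}:=z^g_k+T$ for $k\in\mathbb Z$. The $z_k^g(y)$ are the zeros of $R_g(\cdot,y)$ in increasing order, with $\partial_sR_g<0$ for even $k$ and $\partial_sR_g>0$ for odd $k$. By \eqref{osc}, for small $\ve>0$,
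\begin{equation}\label{signs}R_g(\min z_0^g-\ve,\cdot)>0>R_g(\max z_0^g+\ve,\cdot).\end{equation}
Another choice of minimum points shifts the labels $k$ by an even integer.

If $f=(1+D/c)g$ also belongs to $\mathcal U$, then $R_f=R_g+c^{-1}\partial_sR_g$, so the zeros of $R_f$ and $R_g$ interlace. There is a unique labelling for $f$ such that
\begin{equation}\label{interlace}z_k^f<z_k^g<z_{k+1}^f\quad\text{if }c>0,\qquad z_{k-1}^f<z_k^g<z_k^f\quad\text{if }c<0.\end{equation}
We fix a labelling for $g_0=v$ and carry it along the chain by this rule. Since $v$ and $g_{2m}=v^p$ have the same superlevel intervals,
\begin{equation}\label{ell}z_0^{g_0}=z_0^{g_{2m}}+\ell T\quad\text{for some }\ell\in\mathbb Z.\end{equation}
If $f$ is obtained from $g$ by two links with constants $c,c'$, then $z_0^g$ lies in
\begin{equation}\label{two}(z_0^f,z_2^f)\ \text{ if }c,c'>0,\qquad(z_{-1}^f,z_1^f)\ \text{ if }cc'<0,\qquad(z_{-2}^f,z_0^f)\ \text{ if }c,c'<0.\end{equation}
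These intervals have length $T$, so they determine the labelling for $f$. Exchanging two adjacent links therefore does not change $\ell$, and $\ell$ is independent of the ordering.

\medskip

\noindent\textbf{Step 3} We have $\ell\geq1$, $m>4$ and $d>4$.

Let $s_0=z_0^g(y_0)$ be the minimum of $z_0^g$. By \eqref{signs}, $R_g(s_0,\cdot)\geq0$ on $\R$, with equality at $y_0$. Now
$$\partial_s^2R_g=\partial_y^2R_g+2\omega\cot(\omega y)\,\partial_yR_g-\omega^2R_g.$$
At $(s_0,y_0)$ the right-hand side equals $\partial_y^2R_g$ if $0<y_0<T/2$, and $3\partial_y^2R_g$ if $y_0\in\{0,T/2\}$. The maximum is treated in the same way. Thus at both borderline positions $R_g=0$ and $\partial_sR_g<0$, while
$$\partial_s^2R_g\geq0\ \text{ at the minimum of }z_0^g,\qquad\partial_s^2R_g\le0\ \text{ at the maximum of }z_0^g.$$

Let $\alpha,\beta>0$. For two links $f=(1+D/\beta)(1-D/\alpha)g$ we have
$$R_f=R_g+\frac{(\alpha-\beta)\partial_sR_g-\partial_s^2R_g}{\alpha\beta}.$$
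If $\alpha>\beta$ this is negative at the minimum, and if $\alpha\le\beta$ it is non-negative at the maximum. Together with \eqref{two} this yields
\begin{align}
\min z_0^g&>\min z_0^f\quad\text{if }\alpha>\beta,\label{low}\\
\max z_0^g&\le\max z_0^f\quad\text{if }\alpha\le\beta.\label{up1}
\end{align}
For $f=(1+D/\beta)(1+D/\alpha)g$ we get $R_f<0$ at the maximum, so $z_0^g(y_0)<z_1^f(y_0)$ by \eqref{two}. Hence
\begin{equation}\label{up2}\max z_0^g<\max z_0^f+T/2.\end{equation}
By \eqref{interlace}, inequality \eqref{up2} also holds for a single link with $c>0$, and the inequality in \eqref{up1} holds for a single link with $c<0$.

Pairing $b+j$ with $-(a+j)$ and using \eqref{low}, we obtain $\ell\geq1$ from \eqref{ell}. Suppose now that $m\le4$ or $d\le4$. Pair $b+j+4$ with $-(a+j)$ for $0\le j\le m-5$, and apply \eqref{up1} to these pairs and to the remaining negative links. At most four positive links are left. They form at most two groups to which \eqref{up2} applies. Therefore $\ell T<T$, a contradiction.

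\medskip

\noindent\textbf{Step 4} Proof of \eqref{winding}.

Let $A\cos\omega(t-s_g)$, with $A\geq0$, be the first harmonic of $g\in\mathcal U$. Then
$$\int_0^{T/2}R_g(s,y)\sin^2\omega y\,dy=-\frac{AT}{2}\sin\omega(s-s_g).$$
By \eqref{signs} we have $A>0$, and we can choose $s_g\in[\min z_0^g,\max z_0^g]$. For one link $f=(1+D/c)g$ we have $s_g-s_f\equiv\omega^{-1}\arctan(\omega/c)$ modulo $T$. By \eqref{osc} and \eqref{interlace}, $s_g-s_f$ lies in $(-T/2,T)$ if $c>0$ and in $(-T,T/2)$ if $c<0$. So the congruence is an equality, and $s_{g_0}-s_{g_{2m}}=\Phi(\omega)/\omega$. Both $s_{g_0}$ and $s_{g_{2m}}+\ell T$ lie in the range of $z_0^{g_0}$, and \eqref{winding} follows from \eqref{osc}.

\medskip

\noindent\textbf{Step 5} The remaining estimates.

From $\pi<\Phi(\omega)<m\omega/b$ we get $bT<2m$. Since $(\log v)'\geq-b$, the oscillation of $\log v$ is less than $2m$. As $\int_0^T(v^p-v)\,dt=0$, the function $v$ takes the value $1$, and so $|\log v|\le2m$.

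Parseval's identity applied to $P(D)v'=pv^{p-1}v'$ gives $M(\omega)\le pe^{2m(p-1)}$. The angles $\phi_j:=\arctan\frac{\omega}{b+j}$ add up to more than $\pi$. Hence
$$\frac{\pi^2}{2m}<\frac12\sum\phi_j^2\le\log M(\omega)\le(2m+1)(p-1).$$
Since $m>4$, this implies $p-1>2/m^2$.
\end{proof}

We can now identify the possible limits at $t=-\infty$.

\begin{lemma}\label{zero} Let $v\geq0$ be a bounded solution to \eqref{ode} on $\R$.
\begin{itemize}
\item[(i)] If $v\le\frac12$ on $(-\infty,0]$, then $v\equiv0$.
\item[(ii)] If $\inf v>0$ and \eqref{R} holds, then $v\equiv1$.
\end{itemize}
\end{lemma}

\begin{proof} (i) We have $v^p\le2^{1-p}v+Ce^{dt}$ on $\R$. Since $P(d)=1$, \eqref{kernel} gives $v\le2^{1-p}K*v+Ce^{dt}$, and by iteration $v\le Ce^{dt}$. The same bound holds for the $g_i$. Thus $z:=e^{-dt/2}v$ and its derivatives up to order $2m$ decay exponentially at both ends, and
$$P(D+d/2)z=e^{(p-1)dt/2}z^p.$$
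The operator on the left contains only even derivatives. Multiplying by $z'$ and integrating, we obtain $\int e^{(p-1)dt/2}z^{p+1}dt=0$.

(ii) We use the Poincar\'e--Bendixson theorem of \cite{MS}. It concerns $C^1$ cyclic systems $x_i'=F_i(x_i,x_{i+1})$, with indices modulo $k$, on a convex open set $O\subset\R^k$ where each $\partial F_i/\partial x_{i+1}$ has a fixed strict sign. It states that the $\omega$-limit set of an orbit with compact closure in $O$ is an equilibrium, a non-constant periodic orbit, or a set of equilibria together with orbits connecting them. By time reversal the same holds for $\alpha$-limit sets.

The functions \eqref{chain} solve such a system, namely $g_{i-1}'=c_i(g_i-g_{i-1})$ with $g_{2m}=g_0^p$, on $O=\{g_0>0\}$. Its only equilibrium is $v\equiv1$. There is no non-constant periodic orbit, by Lemma \ref{periodic}. There is no homoclinic orbit either, since $w=v-1$ would satisfy both $N_w>m$ and $N_w\le m$ by Lemma \ref{comp}. Hence both limit sets of our solution reduce to the equilibrium. As the solution is not homoclinic, it is constant.
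\end{proof}

\begin{lemma}\label{ends} Let $f\geq0$ be bounded and Lipschitz near $-\infty$. Assume that every locally uniform limit of translates $f(\cdot+t_k)$, $t_k\to-\infty$, solves \eqref{ode}. Then, as $t\to-\infty$, either $f\to0$ or $\liminf f>0$. In the second case $f\to1$ if \eqref{R} holds.
\end{lemma}

\begin{proof} Suppose that $f(s_k)\to0$ for some $s_k\to-\infty$, and that $\limsup f>\ve$ for some $\ve\in(0,\frac12)$. Let $t_k$ be the first point after $s_k$ at which $f=\ve$. Then $t_k\to-\infty$, and a subsequence of $f(\cdot+t_k)$ converges to a solution $v$ with $v(0)=\ve$. Since $v>0$ on $\R$, we must have $t_k-s_k\to\infty$. Thus $v\le\ve$ on $(-\infty,0]$, contradicting Lemma \ref{zero}(i). The last assertion follows from Lemma \ref{zero}(ii).
\end{proof}

The passage from \eqref{eq-main} to \eqref{ode} is standard. We include it, following the method of moving spheres in integral form \cite{CLO,Li} for part (ii).

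\begin{lemma}\label{pde} Let $u\geq0$ satisfy $(-\D)^mu=u^p$ and $u\le C|x|^{-\theta}$ in $B_R\setminus\{0\}$.
\begin{itemize}
\item[(i)] If $|x|^\theta u(x)\to0$ as $x\to0$, then the singularity is removable.
\item[(ii)] If $R=\infty$ and $p<p_S$, then $u$ is radial.
\end{itemize}
\end{lemma}

\begin{proof} Since $\theta p=\theta+2m<n$, a cut-off argument shows that the equation holds across $0$ in the sense of distributions. We also recall that $I(|x|^{-s-2m})=C_s|x|^{-s}$ for $0<s<n-2m$.

(i) Fix $s\in(0,2m/p)$. On a small ball $B_\rho$ we have $u=Au+h$, where $Af:=I(\mathbf 1_{B_\rho}u^{p-1}f)$ and $h$ is poly-harmonic and bounded. As $u^{p-1}=o(|x|^{-2m})$, for small $\rho$ the operator $A$ is a contraction for both norms $\sup_{B_\rho}|x|^\theta|f|$ and $\sup_{B_\rho}|x|^s|f|$. Hence $u=\sum_kA^kh=O(|x|^{-s})$. Then $Au$ is bounded, so $u$ is bounded and elliptic regularity applies.

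(ii) The function $u-I(u^p)$ is poly-harmonic in $\R^n$ and tends to $0$ at infinity. So $u=I(u^p)$, and we may assume that $u>0$. For $z\neq0$ and $0<\rho<|z|$ let
$$u^*(x):=\Big(\frac{\rho}{|x-z|}\Big)^{n-2m}u\Big(z+\frac{\rho^2(x-z)}{|x-z|^2}\Big).$$
With $\sigma:=n+2m-p(n-2m)>0$, a change of variables gives, for $x\in B_\rho(z)$,
\begin{equation}\label{spheres}u(x)-u^*(x)=\int_{B_\rho(z)}G(x,y)\Big(u^p-\Big(\frac{\rho}{|y-z|}\Big)^\sigma(u^*)^p\Big)dy,\end{equation}
where $0<G(x,y)\le C|x-y|^{2m-n}$; see \cite{Li}.

Let $E_\rho:=\{u>u^*\}\cap B_\rho(z)$. By \eqref{spheres}, the supremum $S$ of $(u-u^*)_+$ on $B_\rho(z)$ satisfies $S\le C|E_\rho|^{2m/n}S$. Thus either $E_\rho=\emptyset$ or $|E_\rho|\geq\delta$, with $\delta>0$ uniform as long as $\rho$ stays away from $|z|$. In particular $E_\rho=\emptyset$ for small $\rho$. If $E_\rho=\emptyset$, then \eqref{spheres} gives $u<u^*$ almost everywhere in $B_\rho(z)$, so $|E_{\rho'}|\to0$ as $\rho'\to\rho$. The set of $\rho$ with $E_\rho=\emptyset$ is therefore open. It is also closed, so it equals $(0,|z|)$.

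Now take $z=ke$ with $|e|=1$, and let $\rho\to k$ and then $k\to\infty$. We get $u(x)\le u(x-2(x\cdot e)e)$ whenever $x\cdot e>0$. Since $e$ is arbitrary, $u$ is radial.
\end{proof}

\noindent{\bf\emph{Proof of Theorem \ref{thm-limit}}} We first recall, following \cite{HLY,PQS}, why $u\le C|x|^{-\theta}$ near $0$. Suppose that $|y_k|^\theta u(y_k)\to\infty$ with $y_k\to0$, and let $x_k$ maximize $(|y_k|/2-|x-y_k|)^\theta u(x)$ on $B_{|y_k|/2}(y_k)$. By interior estimates, a subsequence of $u(x_k)^{-1}u(x_k+u(x_k)^{-1/\theta}x)$ converges to a non-negative entire solution which equals $1$ at the origin. By \cite{WX} there is no such solution for $1<p<p_S$.

Consequently, as $\rho\to0$, the family $u_\rho$ is relatively compact in $C^{2m}_{loc}(\R^n\setminus\{0\})$. All its limits are radial, by Lemma \ref{pde}(ii). Therefore
$$f(t):=L^{-1}r^\theta u(re_1),\qquad t=2\log r,$$
satisfies the hypotheses of Lemma \ref{ends}, and $|x|^\theta u(x)-Lf(2\log|x|)\to0$ as $x\to0$. The alternative $f\to0$ is excluded by Lemma \ref{pde}(i). This gives the lower bound, and also \eqref{limit} under \eqref{R}. Lastly, if $n\geq2m^3+2m$ then $p<p_S\le1+2/m^2$.
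\hfill$\square$

\bigskip

We turn to the construction of oscillating solutions. For $q>1$ let $\omega_q>0$ be defined by $M(\omega_q)=q$.

\begin{lemma}\label{exist} If $\Phi'>0$ on $[0,\omega_p]$ and $\Phi(\omega_p)>2\pi$, then \eqref{ode} has a non-constant positive periodic solution.
\end{lemma}

\begin{proof} We use the global Hopf bifurcation theorem \cite{AY} in the following form. Let $F(q,X)$ be a smooth vector field on $\R^k$, with $q$ in an open interval $J$ and $F(q,0)=0$. Assume that at $q=q_*$ the only eigenvalues of $\partial_XF(q,0)$ on the imaginary axis are a simple pair $\pm i\omega_*\neq0$, which crosses the axis transversally. Consider the closure in $J\times(0,\infty)\times\R^k$ of the set of triples $(q,T,X)$ for which the solution through $X$ is non-constant and $T$-periodic. This closure contains $(q_*,2\pi/\omega_*,0)$. The connected component $\mathcal C$ of that point is either non-compact, or contains a second triple in which $X$ is an equilibrium.

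We keep $P$ fixed, and write $P(D)v=v^q$, $q\in(1,\infty)$, as a system for $\log v$ and its first $2m-1$ derivatives. The only equilibrium is $X=0$, and the eigenvalues there are the roots of $P(\lambda)=q$. Let $\omega_*<\omega_p$ be given by $\Phi(\omega_*)=2\pi$, and set $q_*:=M(\omega_*)<p$. Since $M$ is strictly increasing and $\re P'(i\omega_*)=q_*\Phi'(\omega_*)>0$, the theorem applies.

For a non-constant triple let $2\nu$ be the number of zeros of $v'$ in $[0,T)$. By Lemma \ref{periodic}, $\nu$ is locally constant and $T/\nu$ is the least period. Suppose that non-constant triples converge to $(q,T,0)$. After normalization, a subsequence of the functions $v'$ converges in $C^1_{loc}$ to a non-trivial $T$-periodic solution of $P(D)w=qw$. This solution is a sinusoid of frequency $\omega_q$. Thus $\Phi(\omega_q)\in2\pi\mathbb Z$, and $\nu$ extends continuously by the value $T\omega_q/2\pi$.

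It follows that $\nu\equiv1$ on $\mathcal C$. By \eqref{winding}, $\Phi(2\pi/T)$ is never an odd multiple of $\pi$ on $\mathcal C$, and so
$$\pi<\Phi(2\pi/T)<3\pi\quad\text{on }\mathcal C.$$
Hence $T$ stays in a compact subset of $(0,\infty)$, and the starting point is the only constant triple in $\mathcal C$ with $q\le p$. Lemma \ref{periodic} also gives $q\geq1+2/m^2$ and $|\log v|\le2m$ on $\mathcal C$. If we had $q<p$ throughout $\mathcal C$, then $\mathcal C$ would be compact and contain only one constant triple, which is impossible. By connectedness $\mathcal C$ contains a triple with $q=p$, and this triple is non-constant.
\end{proof}

\noindent{\bf\emph{Proof of Theorem \ref{thm-periodic}}} In both cases $\frac{n-2m}{2}<\theta<n-2m$, which is the asserted range of $p$. It remains to check the hypotheses of Lemma \ref{exist}.

\medskip

\noindent\textbf{Case 1} $a=m\geq100$, $b=10$, $p=2$.

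Since $M(10)^2>2\cdot\frac{221}{121}\cdot\frac{244}{144}>4$, we have $\omega_p<10<\sqrt{ab}$, and $\Phi'>0$ on $[0,\omega_p]$ by \eqref{phase}. So it suffices to find $\xi$ with $\Phi(\xi)>2\pi$ and $M(\xi)<2$. Put
$$S_1:=\sum_{j=10}^{m+9}\frac1j-\sum_{j=m}^{2m-1}\frac1j,\qquad S_2:=\sum_{j=10}^{m+9}\frac1{j^2}+\sum_{j=m}^{2m-1}\frac1{j^2}.$$
From $x-x^3/3\le\arctan x\le x$ and $\sum_{j\geq10}j^{-3}<\frac1{180}$ we get
$$\Phi(\xi)\geq\xi S_1-\frac{\xi^3}{540},\qquad2\log M(\xi)\le\xi^2S_2.$$
The trapezoid and midpoint inequalities for convex functions give
$$S_1\geq\log\frac{m+10}{10}+\frac1{20}-\frac1{2m+20}-\log\frac{4m-1}{2m-1},\qquad S_2\le\frac1{9.5}+\frac{10}{m^2}-\frac1{2m}.$$
Thus $S_1>1.74$ and $S_2<0.102$ for $100\le m\le110$, while $S_1>1.8$ and $S_2<0.106$ for $m>110$. Taking $\xi=6.4/S_1<3.68$, we obtain $\Phi(\xi)>6.3>2\pi$ and $2\log M(\xi)<1.38<2\log2$.

\medskip

\noindent\textbf{Case 2} $a$ and $b$ are fixed, $d>4$, $p=1+m/a$, and $m\to\infty$.

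For fixed $\xi$, $M(\xi)$ is bounded uniformly in $m$. Also $M(\xi)\geq c\xi^4$ with $c>0$ independent of $m\geq2$. Hence $\omega_p\to\infty$ and $\omega_p=O(m^{1/4})$. With $\psi:=\Gamma'/\Gamma$ we have, uniformly in $\xi$,
\begin{equation}\label{digamma}\Phi'(\xi)=\re\big(\psi(a+i\xi)-\psi(b+i\xi)\big)+O(1/m).\end{equation}
The harmonic function $\re\psi'$ is positive on $\{\re z\geq\frac12\}$, because it tends to $0$ at infinity and equals $\pi^2/(2\cosh^2\pi\xi)$ at $z=\frac12+i\xi$. So the main term in \eqref{digamma} is at least
$$\re\big(\psi(b+1+i\xi)-\psi(b+i\xi)\big)=\frac{b}{b^2+\xi^2}.$$
This shows that $\Phi'>0$ on $[0,\omega_p]$ for large $m$.

By \eqref{digamma}, $\Phi(\xi)$ converges to $\arg\Gamma(a+i\xi)-\arg\Gamma(b+i\xi)$ as $m\to\infty$. By Stirling's formula, this function tends to $\pi d/2>2\pi$ as $\xi\to\infty$. Hence there is a fixed $\xi$ such that $\Phi(\omega_p)>\Phi(\xi)>2\pi$ for all large $m$.
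\hfill$\square$

\bigskip

For Theorem \ref{thm-entire} we need to replace a singular solution by a regular one with the same behavior at infinity.

\begin{lemma}\label{border} Let $V$ be a positive $T$-periodic solution to \eqref{ode}, possibly constant, with $\kappa:=p\max V^{p-1}<P(d/2)$. Then there is a solution $0<v\le V$ on $\R$ such that $v\to0$ as $t\to+\infty$ and $v-V\to0$ as $t\to-\infty$.
\end{lemma}

\begin{proof} For $0<\tau<1$, let $\mathcal Tf$ be equal to $\tau V$ on $(-\infty,0]$ and to $K*f^p$ on $(0,\infty)$. The map $\mathcal T$ is order preserving. It maps the set of functions with $0\le f\le\tau V$ and $f(\cdot+T)\le f$ into itself. The iterates $\mathcal T^k(\tau V)$ therefore decrease to a fixed point $v_\tau$ in this set, and $v_\tau$ is non-decreasing in $\tau$. The number $s:=\limsup_{t\to\infty}v_\tau/V\le\tau$ satisfies $s\le s^p$. So $v_\tau\to0$ at $+\infty$.

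Let $\tau$ increase to the borderline value $1$. The function $w:=V-\lim v_\tau\geq0$ is bounded, vanishes on $(-\infty,0]$, and satisfies $w\le\kappa K*w$. By \eqref{kernel},
$$\sup e^{-dt/2}w\le\frac{\kappa}{P(d/2)}\sup e^{-dt/2}w<\infty,$$
so $w\equiv0$. The $v_\tau$ are uniformly Lipschitz on $(0,\infty)$. Hence there are points $t_\tau\to\infty$ with $v_\tau(t_\tau)=V(t_\tau)/2$. Translating by multiples of $T$ and passing to a subsequence, we obtain a solution $v$ on $\R$ with $0<v\le V$, $v(\cdot+T)\le v$, and $v(t_0)=V(t_0)/2$ for some $t_0$.

The limits $V_\pm:=\lim_{k\to\pm\infty}v(\cdot+kT)$ are $T$-periodic solutions below $V$. Again $s:=\max V_\pm/V$ satisfies $s\le s^p$, so $s\in\{0,1\}$. If $s=1$ then $V_\pm\equiv V$, because $K>0$. Since $V_+(t_0)\le V(t_0)/2\le V_-(t_0)$, we get $V_+\equiv0$ and $V_-\equiv V$.
\end{proof}

\noindent{\bf\emph{Proof of Theorem \ref{thm-entire}}} Here $t=-2\log r$ and $b=\frac{m}{p-1}$.

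(i) By \cite{WX}, for every positive entire solution with $p>1$ the functions $U_i:=(-\D)^iu$, $0\le i\le m$, are positive. Being radial, they are decreasing. For $i<m$ and $s\geq r$ we then have $-s^{n-1}U_i'(s)\geq r^nU_{i+1}(r)/n$, and so $U_i(r)\geq r^2U_{i+1}(r)/(n(n-2))$. Thus $u\geq cr^{2m}u^p$, which means that $v$ is bounded. By Lemma \ref{zero}(i) and Lemma \ref{ends}, $v\to1$ as $t\to-\infty$.

Suppose that two distinct radial solutions agree at the origin. By ODE uniqueness their difference has a Taylor expansion $Ar^{2k}+O(r^{2k+2})$ with $A\neq0$ and $k\geq1$. The corresponding solution $w$ to \eqref{lin} is asymptotic, together with its derivatives, to a non-zero multiple of $e^{-(b+k)t}$ as $t\to+\infty$. Choose an ordering which starts with $b$ and the $m$ negative constants. Then $w_0,\dots,w_{m+1}$ alternate in sign for large $t$. So $N_w\geq m+1$, contradicting Lemma \ref{comp}(iii).

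(ii) Letting first $n\to\infty$, so that $a\to\infty$, and then $p=1+m/b\to\infty$, we find
$$\frac{M(2)^2}{p^2}\to\frac4{m^2}\prod_{j=1}^{m-1}\Big(1+\frac4{j^2}\Big),\qquad\Phi(2)\to\frac\pi2+\sum_{j=1}^{m-1}\arctan\frac2j.$$
For $m=12$ the first limit is less than $0.84$, and the second exceeds $\frac\pi2+4.76>2\pi$. The first decreases and the second increases with $m\geq12$. Hence $\omega_p>2$ and $\Phi(2)>2\pi$ if $p\geq p_0(m)$ and $n$ is large. Since $M(\xi)\geq\xi/b$, we also have $\omega_p\le pb<\sqrt{ab}$ for large $n$. By \eqref{phase} and Lemma \ref{exist} there is a non-constant periodic solution $V$. By Lemma \ref{periodic}, $V\le e^{2m}$.

As $a\to\infty$ we have $P(d/2)\to\infty$, so $pe^{2m(p-1)}<P(d/2)$ for large $n$. We apply Lemma \ref{border} to the constant $1$ and to $V$, and call the resulting radial solutions $u_1$ and $u_2$. They have the asserted behavior at infinity, and they extend across the origin by Lemma \ref{pde}(i). The inequality $v'\geq-bv$ says that they are non-increasing in $r$. So they are positive, and hence smooth, on $\R^n$. Moreover,
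$$p\,u_i^{p-1}\le\frac{L^{p-1}P(d/2)}{|x|^{2m}}=\frac1{|x|^{2m}}\prod_{j=0}^{m-1}\Big(\frac{n-2m}{2}+2j\Big)^2.$$
The product is the constant in the Hardy--Rellich inequality for $(-\D)^m$, so both solutions are stable.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AY} J. C. Alexander and J. A. Yorke, Global bifurcations of periodic orbits, \emph{Amer. J. Math.}, \textbf{100} (1978), 263-292.

\bibitem{AW} J. H. Andrade and J. Wei, Asymptotics for positive singular solutions to subcritical sixth order equations, Preprint (2022).

\bibitem{Ast} I. Astashova, On power and non-power asymptotic behavior of positive solutions to Emden--Fowler type higher-order equations, \emph{Adv. Difference Equ.}, (2013), Art. 220.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.}, \textbf{42} (1989), 271-297.

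\bibitem{CLO} W. Chen, C. Li and B. Ou, Classification of solutions for an integral equation, \emph{Comm. Pure Appl. Math.}, \textbf{59} (2006), 330-343.

\bibitem{DDWW} J. D\'avila, L. Dupaigne, K. Wang and J. Wei, A monotonicity formula and a Liouville-type theorem for a fourth order supercritical problem, \emph{Adv. Math.}, \textbf{258} (2014), 240-285.

\bibitem{DLS} J. I. D\'iaz, M. Lazzo and P. G. Schmidt, Asymptotic behavior of large radial solutions of a polyharmonic equation with superlinear growth, \emph{J. Differential Equations}, \textbf{257} (2014), 4249-4276.

\bibitem{FK} R. L. Frank and T. K\"onig, Classification of positive singular solutions to a nonlinear biharmonic equation with critical exponent, \emph{Anal. PDE}, \textbf{12} (2019), 1101-1113.

\bibitem{GG} F. Gazzola and H.-Ch. Grunau, Radial entire solutions for supercritical biharmonic equations, \emph{Math. Ann.}, \textbf{334} (2006), 905-936.

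\bibitem{GS} B. Gidas and J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.}, \textbf{34} (1981), 525-598.

\bibitem{HLY} X. Huang, Y. Li and H. Yang, Super polyharmonic property and asymptotic behavior of solutions to the higher order Hardy--H\'enon equation near isolated singularities, Preprint (2022).

\bibitem{HW} A. Hyder and J. Wei, Higher order conformally invariant equations in $\R^3$ with prescribed volume, arXiv preprint (2019).

\bibitem{JX} T. Jin and J. Xiong, Asymptotic symmetry and local behavior of solutions of higher order conformally invariant equations with isolated singularities, arXiv:1901.01678.

\bibitem{JL} D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, \emph{Arch. Rational Mech. Anal.}, \textbf{49} (1973), 241-269.

\bibitem{Konig} T. K\"onig, Classification and non-degeneracy of Delaunay-type solutions to the polyharmonic Yamabe equation, Preprint (2026), arXiv:2612.02331.

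\bibitem{Kozlov} V. A. Kozlov, On Kneser solutions of higher order nonlinear ordinary differential equations, \emph{Ark. Mat.}, \textbf{37} (1999), 305-322.

\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, \emph{J. Eur. Math. Soc.}, \textbf{6} (2004), 153-180.

\bibitem{MS} J. Mallet-Paret and H. L. Smith, The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems, \emph{J. Dynam. Differential Equations}, \textbf{2} (1990), 367-421.

\bibitem{MR} P. J. McKenna and W. Reichel, Radial solutions of singular nonlinear biharmonic equations and applications to conformal geometry, \emph{Electron. J. Differential Equations}, (2003), no. 37, 1-13.

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, \emph{Duke Math. J.}, \textbf{139} (2007), 555-579.

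\bibitem{WX} J. Wei and X. Xu, Classification of solutions of higher order conformally invariant equations, \emph{Math. Ann.}, \textbf{313} (1999), 207-228.

\bibitem{Yang} H. Yang, Asymptotic behavior of positive solutions to a nonlinear biharmonic equation near isolated singularities, \emph{Calc. Var. Partial Differential Equations}, \textbf{59} (2020), Art. 130.

\end{thebibliography}
\end{document}
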